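\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\bad}{\Delta_{\mathrm{bad}}}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Weyl sums and the almost sure discrepancy\\ of quadratic sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the growth of the discrepancy $D_N$ of the sequence $\al n^2$ modulo one for almost every $\al$. It was known to lie between $N^{-1/2}(\log N)^{1/4}$, along a subsequence, and $N^{-1/2}(\log N)^{3/2+\eps}$. We prove that, for non-decreasing $g$, one has $D_N=O(N^{-1/2}g(N))$ almost everywhere if and only if $\sum_N N^{-1}g(N)^{-4}<\infty$. The same test holds for $\al P(n)$ with any quadratic $P\in\Z[X]$. For the skew-shift orbits $\al n^2+\beta n$ with generic $(\al,\beta)$, it holds with $6$ in place of $4$. For higher powers $\al n^\nu$ we lower the exponent $3/2$ to $1/4$. The main work is to find cancellation between the Weyl sums at different multiples of $\al$, which we reduce to counting integer points on quadrics.
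\end{abstract}

\section{Introduction and main results}

How closely does an arithmetically generated sequence imitate independent random points? For a sequence $x_1,x_2,\ldots$ in $\R/\Z$, the standard measure is the \emph{discrepancy}
$$
D_N:=\sup_J\left|\frac{\#\{n\le N: x_n\in J\}}{N}-|J|\right|,
$$
where $J$ runs over all arcs. Equidistribution means that $D_N\to0$. The rate of convergence separates sequences which the ergodic theorem cannot tell apart.

The reference case is that of independent uniform points. By the Chung--Smirnov law, $\limsup ND_N/\sqrt{N\log\log N}$ is then almost surely positive and finite. The simplest deterministic case is the circle rotation $x_n=\al n$, which is far more regular. Khinchin showed that, for non-decreasing $\varphi>0$, the bound $ND_N=O(\log N\cdot\varphi(\log\log N))$ holds for almost every $\al$ if and only if $\sum1/\varphi(n)<\infty$. At the opposite end, $x_n=\al a_n$ with lacunary integers $a_n$ has the same order of growth as independent points \cite{Phi}. See \cite{DT} for these results.

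Much less is known between these extremes. For any increasing sequence of integers $a_n$, Erd\H{o}s--Koksma \cite{EK} and Cassels \cite{Cas} proved that $ND_N\ll\sqrt N(\log N)^{5/2+\eps}$ for almost every $\al$. In 1981, Baker \cite{Bak} improved this to
\begin{equation}\label{eq:baker}
ND_N\ll\sqrt N(\log N)^{3/2+\eps}.
\end{equation}
In this generality the exponent cannot be taken below $1/2$ \cite{BP}. If the arc $J$ is fixed, then $1/2+\eps$ is admissible \cite{ABS,LR}, but that result does not control the supremum over $J$.

\medskip

In this paper, we consider the first nonlinear example, $x_n=\al n^2$. Its Weyl sums have been studied since Hardy and Littlewood \cite{HL}, and Fiedler, Jurkat and K\"orner \cite{FJK} found their almost sure growth. Their theorem implies that, almost surely, $ND_N\ge\sqrt N(\log N)^{1/4}$ infinitely often. In the other direction, the bound used in the literature is still \eqref{eq:baker}; see \cite{AL2}. Aistleitner and Larcher \cite{AL1} determined the almost sure order up to a factor $N^\eps$ for all integer polynomials of degree at least two, and they asked for logarithmic precision. For squares, what remains is the following.

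\begin{prob}\label{prob}
Find the exact growth of the discrepancy of $(\al n^2)_{n\geq1}$ for almost every $\al$.
\end{prob}

We solve this problem. The approach has points in common with the work of Han, Lemm and Schlag \cite{HLS} on the skew-shift Schr\"odinger cocycle. They average an expansion of the transfer matrices over the phases of the skew-shift. At fourth order, only terms obeying linear constraints survive, and a further average over the frequency counts solutions of a quadratic Diophantine equation. They then study the resulting Weyl sums by a second moment argument and by rational approximation. We follow them in using these two tools for our lower bounds. A similar Diophantine count arises from the Fourier expansion of the discrepancy, with the position of the arc in the role of the phase.

Our results are as follows.

\begin{itemize}
\item Theorem \ref{thm:main1} is an integral test for the discrepancy of quadratic sequences. It shows that the correct power of $\log N$ in Problem \ref{prob} is $1/4$. When the linear coefficient is chosen independently, the correct power is $1/6$.
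\item Theorem \ref{thm:main2} gives the probability of a large discrepancy up to constant factors. It is the technical core of the paper.
\item Theorem \ref{thm:main3} treats $\al n^\nu$ with $\nu\geq3$. It gives the exact order of the first four moments and replaces $3/2$ by $1/4$ in \eqref{eq:baker}.
\end{itemize}

Section 2 contains the statements and the results we quote. Section 3 turns the problem into a count of solutions to Diophantine equations. The upper bound in Theorem \ref{thm:main2} is proved in Section 4, the lower bound and Theorem \ref{thm:main1} in Section 5, and Theorem \ref{thm:main3} in Section 6.

\section{Main results}

\subsection{Setup}

We study two quadratic families, each with its own exponent $\sigma$.
\begin{enumerate}[label=(\Roman*)]
\item $x_n=\al P(n)$, where $P\in\Z[X]$ is a fixed polynomial of degree two and $\al\in[0,1]$. Here $\sigma:=4$.
\item $x_n=\al n^2+\beta n$, where $(\al,\beta)\in[0,1]^2$. Here $\sigma:=6$.
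\end{enumerate}
Rotating all points does not change $D_N$, so in (I) we assume $P(n)=An^2+Bn$ with $A\ne0$. In (II) we put $P(n):=n^2$, $A:=1$ and $B:=0$.

The symbols $\P$, $\E$ and $\|\cdot\|_p$ refer to Lebesgue measure on the parameters. We write $e(x):=\exp(2\pi ix)$, and $\|x\|$ is the distance from $x$ to $\Z$. Implied constants may depend on $P$. Finally,
$$
S_M(k):=\sum_{n=1}^Me(kx_n),\qquad Z_N:=\max_{1\le M\le N}MD_M.
$$

\subsection{The almost sure growth}

\begin{thm}[First main result]\label{thm:main1}
Let $g:[1,\infty)\to[1,\infty)$ be non-decreasing. In both families, for almost every choice of the parameters,
$$
\limsup_{N\to\infty}\frac{ND_N}{\sqrt N\,g(N)}=
\begin{cases}
0,&\text{if }\ \sum_{N\ge1}N^{-1}g(N)^{-\sigma}<\infty,\\
\infty,&\text{otherwise}.
\end{cases}
$$
\end{thm}

\begin{rmk}
\begin{enumerate}[label=(\roman*)]
\item In particular, for almost every $\al$ the sequence $\al n^2$ satisfies
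$$
ND_N\ll\sqrt N(\log N)^{1/4}(\log\log N)^{1/4+\eps}
$$
for every $\eps>0$, and this fails for $\eps=0$.
\item The new part is the convergent case. The divergent case already holds for the single Weyl sum $S_N(1)$, by \cite{FJK} for $P(n)=n^2$ and by \cite{FK} for family (II). Thus the supremum over all arcs obeys the same test as one Fourier mode.
\item The theorem applies to the skew-shift orbit $\binom n2\omega+ny+x$. For almost every $(\omega,y)$ the exponent is $\sigma=6$. For $y=0$ and almost every $\omega$ it is $\sigma=4$.
\end{enumerate}
\end{rmk}

\subsection{The tail of the distribution}

\begin{thm}[Second main result]\label{thm:main2}
In both families there are constants $c,C,N_0>0$ such that, for $N\ge N_0$,
\begin{align}
\P\big(Z_N>t\sqrt N\big)&\le Ct^{-\sigma}&&\text{for all }t\ge(\log\log N)^3,\label{eq:upper}\\
\P\big(Z_N>t\sqrt N\big)&\ge ct^{-\sigma}&&\text{for all }1\le t\le c\sqrt N.\label{eq:lower}
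\end{align}
\end{thm}

The exponents $4$ and $6$ also govern the tails of the limit laws of quadratic Weyl sums \cite{JvH,CM}. We do not prove \eqref{eq:upper} for bounded $t$. This does not affect Theorem \ref{thm:main1}, which uses only $t\gg(\log N)^{1/\sigma}$.

\subsection{Higher powers}

\begin{thm}[Third main result]\label{thm:main3}
Let $\nu\ge3$ be an integer and let $x_n=\al n^\nu$. Then
$$
\sqrt N\ll\E[ND_N]\le\|Z_N\|_4\ll\sqrt N.
$$
If $g$ is non-decreasing and $\sum N^{-1}g(N)^{-4}<\infty$, then $ND_N=o(\sqrt N\,g(N))$ for almost every $\al$.
\end{thm}

For $\nu\ge3$ we do not expect the exponent $1/4$ to be sharp, and the exact almost sure order remains open. Lower bounds for Weyl sums of higher degree can be found in \cite{CKMS}.

\subsection{Discussion of the method}

The Erd\H os--Tur\'an inequality bounds $ND_N$ in terms of $\sum_{k\le N}|S_N(k)|/k$. Each dyadic range $K\le k<2K$ typically contributes about $\sqrt N$ to this sum, so a factor $\log N$ is lost. There are two difficulties in removing it.

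The first is to find cancellation in $k$, uniformly in the position of the arc. A mean square estimate cannot do this, because it allows all the variance at scale $1/K$ to sit in one short arc. We use the fourth moment. It counts solutions of
\begin{equation}\label{eq:system}
k_1+k_2=k_3+k_4,\qquad k_1P(n_1)+k_2P(n_2)=k_3P(n_3)+k_4P(n_4).
\end{equation}
Equations of a similar kind arise for the pair and triple correlations of $\al n^2$ \cite{RS,TW}. For most $(k_1,\ldots,k_4)$, the number of solutions is smaller by a power of $K$ than H\"older's inequality suggests.

The second difficulty is that this fourth moment still carries powers of $\log N$, so it is of no use for small $k$. There we show that the events on which $S_M(k)$ is large are nearly disjoint for different $k$. This is an overlap estimate of the kind familiar from metric Diophantine approximation \cite{Har}.

We will use four known results. The first goes back to \cite{HL}. The absence of logarithms in it is essential for us.

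\begin{thm}[{\cite[Theorem 6]{FJK}}]\label{thm:FJK}
If $\gcd(a,q)=1$ and $|\xi-a/q|\le q^{-2}$, then, uniformly in $\gamma\in\R$ and $M\ge1$,
$$
\Big|\sum_{n=1}^Me(\xi n^2+\gamma n)\Big|\ll Mq^{-1/2}+q^{1/2}.
$$
\end{thm}

For an integer $\Delta\neq0$, let $\bad$ be its square-full part, that is, the product of the $p^j$ with $p^j\,\|\,\Delta$ and $j\ge2$.

\begin{thm}[{\cite[Theorem 1.1]{BHB}}]\label{thm:BHB}
Let $b_1,\ldots,b_4$ be non-zero integers, $\Delta:=b_1b_2b_3b_4$ and $b:=\max|b_i|$. Suppose that $\bad\le R^{1/20}$. Then the number of primitive $m\in\Z^4$ with $\sum b_im_i^2=0$ and $\max|m_i|\le R$ is
$$
\ll_\eps\bad^{1/4+\eps}\Big(\frac{b^4}{|\Delta|}\Big)^{5/8}\Big(R^{4/3}+\frac{R^2}{|\Delta|^{1/4}}\Big)\prod_{p\mid\Delta}\Big(1+\frac1p\Big)\prod_{p\le R}\Big(1+\frac{\chi(p)}p\Big),
$$
where $\chi$ is the character induced by $(\frac\Delta\cdot)$.
\end{thm}

\begin{thm}[{\cite[Theorem 10]{HB}}]\label{thm:HB}
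Let $F$ be a non-singular integral form of degree $\nu\ge3$ in four variables. The number of primitive zeros $m\in\Z^4$ with $\max|m_i|\le R$ which lie on no line of the surface $F=0$ is $O_{\nu,\eps}(R^{4/3+16/(9\nu)+\eps})$, uniformly in $F$.
\end{thm}

\begin{thm}[\cite{FK}]\label{thm:FK}
Let $g$ be non-decreasing with $\sum N^{-1}g(N)^{-6}=\infty$. In family (II), $\limsup|S_N(1)|/(\sqrt N\,g(N))=\infty$ almost everywhere.
\end{thm}

\section{Reduction to a counting problem}

This section applies to the families (I) and (II), and also to $x_n=\al n^\nu$, for which we put $P(n):=n^\nu$. We fix $N\ge2$. The letter $K$ always denotes a power of two with $1\le K\le N$, and $k\sim K$ means $K\le k<2K$.

\subsection{Dyadic blocks of frequencies}

Let $s(x):=\{x\}-\frac12$. By Vaaler's theorem (see \cite[Chapter 1]{Mon}) there are trigonometric polynomials
$$
s^\pm(x)=\pm\frac1{2N+2}+2\,\mathrm{Re}\sum_{k=1}^Nc_k^\pm e(kx),\qquad|c_k^\pm|\le\frac1k,
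$$
with $s^-\le s\le s^+$. Put $c_k^\pm:=0$ for $k>N$. For an interval $I$ of integers, define
$$
T^\pm_{K,I}(\theta):=\sum_{k\sim K}c_k^\pm e(-k\theta)\sum_{n\in I}e(kx_n),\qquad
Y_K:=\max_\pm\max_{M\le N}\sup_\theta|T^\pm_{K,[1,M]}(\theta)|.
$$
The indicator function of an arc $[a,b)$ equals $(b-a)+s(x-b)-s(x-a)$. Summing over $x=x_1,\ldots,x_M$ and inserting $s^\pm$, we obtain
\begin{equation}\label{eq:blocks}
Z_N\le1+4\sum_KY_K.
\end{equation}

\subsection{The fourth moment}

Let $\cN(K,I)$ be the number of solutions of \eqref{eq:system} with all $k_i\sim K$ and all $n_i\in I$. For $0\le j\le\log_2N$, let $\cD_j$ be the family of intervals $(i2^j,(i+1)2^j]$, $i\geq0$, whose integer points lie in $[1,N]$.

\begin{lm}\label{lm:fourth}
We have
$$
\|Y_K\|_4\ll\sum_{0\le j\le\log_2N}\Big(K^{-3}\sum_{I\in\cD_j}\cN(K,I)\Big)^{1/4}.
$$
\end{lm}

\begin{proof}
Let $T=T^\pm_{K,I}$. The trigonometric polynomial $T^2$ has at most $2K$ frequencies. Hence Cauchy--Schwarz and Parseval give
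$$
\sup_\theta|T|^4\le2K\int_0^1|T|^4\,d\theta.
$$
Expand $|T|^4$. The integral over $\theta$ enforces the first equation in \eqref{eq:system}. The expectation of $e(k_1x_{n_1}+k_2x_{n_2}-k_3x_{n_3}-k_4x_{n_4})$ is $0$ or $1$, and it is $0$ unless the second equation holds. Since $|c_k^\pm|\le1/K$, it follows that
$$
\E\sup_\theta|T|^4\le2K^{-3}\cN(K,I).
$$
By the binary expansion of $M$, the interval $[1,M]$ is a disjoint union of at most one interval from each $\cD_j$. Therefore
$$
Y_K\le\sum_\pm\sum_j\Big(\sum_{I\in\cD_j}\sup_\theta|T^\pm_{K,I}|^4\Big)^{1/4},
$$
and the lemma follows from Minkowski's inequality.
\end{proof}

\subsection{Generic quadruples}

By a \emph{quadruple} we mean $(k_1,\ldots,k_4)$ with all $k_i\sim K$ and $k_1+k_2=k_3+k_4$. There are at most $K^3$ of them. Put $\Delta:=k_1k_2k_3k_4$. We call the quadruple \emph{generic} if $K\ge2$ and $\bad\le K^{2/125}$. From now on,
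$$
\delta:=1/2000.
$$

\begin{lm}\label{lm:generic}
The number of non-generic quadruples is $O(K^{3-\delta})$.
\end{lm}

\begin{proof}
We may assume $K\geq2$. Put $V:=K^{1/1000}$. Comparing the powers of each prime shows that
$$
\bad\le\prod_i(k_i)_{\mathrm{bad}}\prod_{i<j}\gcd(k_i,k_j)^2.
$$
If all four square-full parts and all six greatest common divisors are at most $V$, then $\bad\le V^{16}=K^{2/125}$.

There are $O(\sqrt x)$ square-full numbers up to $x$, so $O(KV^{-1/2})$ integers $k\sim K$ have square-full part larger than $V$. At most $\sum_{d>V}(2K/d)^2\ll K^2/V$ pairs have greatest common divisor larger than $V$. Any three entries of a quadruple determine the fourth. Hence $O(K^3V^{-1/2})$ quadruples are non-generic.
\end{proof}

For these exceptional quadruples we use a general bound. Let $I\subset\Z$ be finite and $W(\al):=\sum_{m\in I}e(\al m^\nu)$, with $\nu\ge2$. By H\"older's inequality,
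\begin{equation}\label{eq:holder}
\#\{m\in I^4:k_1m_1^\nu+k_2m_2^\nu=k_3m_3^\nu+k_4m_4^\nu\}\le\int_0^1|W(\al)|^4\,d\al.
\end{equation}
For $\nu=2$ and $I=[-R,R]\cap\Z$ with $R\geq1$, the right side is $O(R^2\log2R)$, by the classical mean square bound for the number of representations as a sum of two squares.

\section{Proof of the upper tail bound in Theorem \ref{thm:main2}}

\subsection{High and low frequencies}

We now work in family (I) or (II). The first proposition handles large $K$.

\begin{prop}\label{prop:high}
We have $\|Y_K\|_4\ll K^{-\delta/4}(\log N)^{5/4}\sqrt N$.
\end{prop}

For small $K$ we record how many of the Weyl sums in a block are large. For $\mu\ge1$, let
$$
X_k:=N^{-1/2}\max_{M\le N}|S_M(k)|,\qquad F_{K,\mu}:=\frac1K\#\{k\sim K:X_k>\mu\}\in[0,1].
$$

\begin{prop}\label{prop:low}
We have $\E[F_{K,\mu}^2]\ll\mu^{-\sigma}(\mu^{-4}+K^{-1/2})$.
\end{prop}

We first show how these two estimates combine, and prove them afterwards.

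\begin{proof}[Proof of \eqref{eq:upper}]
Let $N$ be large and $t\ge(\log\log N)^3$. Let $J$ be the least integer with $2^{J\delta/4}\ge t(\log N)^{5/4}$. Then
$$
J\ll\log t+\log\log N\ll t^{1/3}.
$$
By Proposition \ref{prop:high}, $\|\sum_{K\ge2^J}Y_K\|_4\ll\sqrt N/t$. Hence
\begin{equation}\label{eq:hightail}
\P\Big(\sum_{K\ge2^J}Y_K>\frac{t\sqrt N}{20}\Big)\ll t^{-8}.
\end{equation}

Put $\lambda:=t/(20J)$. Then $\lambda\gg t^{2/3}$, so $\lambda\ge1$ and $J\ll\lambda^{1/2}$. Let $\mu$ run over $\lambda,2\lambda,4\lambda,\ldots$. We have $X_k\le\lambda+\sum_\mu\mu\mathbf 1_{X_k>\mu}$ and $Y_K\le\sqrt N\,K^{-1}\sum_{k\sim K}X_k$. It follows that
\begin{equation}\label{eq:lowsum}
N^{-1/2}\sum_{K<2^J}Y_K\le\frac t{20}+\sum_\mu\mu f_\mu,\qquad f_\mu:=\sum_{K<2^J}F_{K,\mu}.
\end{equation}
Let $p\in\{2,8\}$. Since $F_{K,\mu}^p\le F_{K,\mu}^2$, Proposition \ref{prop:low} gives
$$
\|f_\mu\|_p\ll\mu^{-\sigma/p}\sum_{K<2^J}\big(\mu^{-4/p}+K^{-1/(2p)}\big)\ll\mu^{-\sigma/p}(J\mu^{-1/2}+1)\ll\mu^{-\sigma/p}.
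$$
As $2<\sigma<8$, summing geometric series yields
$$
\Big\|\sum_{\mu\le t}\mu f_\mu\Big\|_8\ll t^{1-\sigma/8},\qquad\Big\|\sum_{\mu>t}\mu f_\mu\Big\|_2\ll t^{1-\sigma/2}.
$$
By Chebyshev's inequality, each of these two sums exceeds $t/20$ with probability $O(t^{-\sigma})$. Together with \eqref{eq:blocks}, \eqref{eq:hightail} and \eqref{eq:lowsum}, this shows that
$$
Z_N\le1+\tfrac45t\sqrt N\le t\sqrt N
$$
outside a set of measure $O(t^{-\sigma})$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:high}}

The intervals in $\cD_j$ are disjoint, so $\sum_{I\in\cD_j}\cN(K,I)\le\cN(K,[1,N])$. By Lemma \ref{lm:fourth}, it suffices to prove
\begin{equation}\label{eq:count}
\cN(K,[1,N])\ll K^{3-\delta}N^2\log N.
\end{equation}

Put $m_i:=2An_i+B$, so that $4AP(n_i)=m_i^2-B^2$. The terms $B^2$ cancel in \eqref{eq:system} because $k_1+k_2=k_3+k_4$. Hence every solution gives a distinct solution of
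\begin{equation}\label{eq:quadric}
k_1m_1^2+k_2m_2^2=k_3m_3^2+k_4m_4^2,\qquad|m_i|\le R:=(2|A|+|B|)N.
\end{equation}
By \eqref{eq:holder}, each quadruple contributes $O(N^2\log N)$. This proves \eqref{eq:count} for bounded $K$. By Lemma \ref{lm:generic}, it also disposes of the non-generic quadruples.

Fix a generic quadruple. Write a non-zero solution of \eqref{eq:quadric} as $m=\ell m'$ with $m'$ primitive and $1\leq\ell\leq R$. By \eqref{eq:holder}, the solutions with $\ell>\sqrt N$ number
$$
\ll\sum_{\ell>\sqrt N}(R/\ell)^2\log N\ll N^{3/2}\log N.
$$
If $\ell\le\sqrt N$, then $R/\ell\ge\sqrt K$, and so $\bad\le K^{2/125}\le(R/\ell)^{1/20}$. Thus Theorem \ref{thm:BHB} applies with coefficients $k_1,k_2,-k_3,-k_4$, radius $R/\ell$ and $\eps=1/4$. In it, $b^4/|\Delta|\le16$ and $|\Delta|^{1/4}\ge K$, and the two products over primes are $O(\log2K)$ and $O(\log N)$. The number of $m'$ is therefore
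$$
\ll K^{1/100}\big((N/\ell)^{4/3}+(N/\ell)^2K^{-1}\big)\log N.
$$
We sum over $\ell$ and use $K\le N$. A generic quadruple then contributes $O(K^{-1/3}N^2\log N)$ solutions. This proves \eqref{eq:count}.
\qed

\subsection{Proof of Proposition \ref{prop:low}}

We begin by locating the large values of a quadratic Weyl sum. The following lemma is a standard consequence of Theorem \ref{thm:FJK}.

\begin{lm}\label{lm:inverse}
There is an absolute constant $C_0$ with the following property. Let $\xi$ be irrational, $\gamma\in\R$ and $\mu\ge1$. Suppose that $|\sum_{n=1}^Me(\xi n^2+\gamma n)|>\mu\sqrt N$ for some $M\le N$. Then there are coprime integers $a$ and $q\geq1$ with
$$
q\le Q:=\frac{C_0N}{\mu^2},\qquad|q\xi-a|\le\rho:=\frac{C_0}{N\mu^2},\qquad\|q\gamma\|\ll\mu^{-2}\Big(\frac Qq\Big)^{1/2}.
$$
\end{lm}

\begin{proof}
Call the sum $S$. Choose $q\ge1$ and $a$ to minimize
$$
h:=\frac qN+N\eta,\qquad\eta:=|q\xi-a|.
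$$
Then $\gcd(a,q)=1$, and $h\le2$ by Dirichlet's theorem. Hence $q\eta\le h^2/4\le1$. We claim that
\begin{equation}\label{eq:height}
|S|\ll\sqrt{N/h}.
\end{equation}
If $q\ge Nh/2$, this follows from Theorem \ref{thm:FJK}, since $q\le2N$.

Otherwise $h/(2N)<\eta\le h/N$. By Dirichlet's theorem there are coprime $a',q'$ with $1\le q'\le2/\eta$ and $|q'\xi-a'|\le\eta/2$. The fractions $a/q$ and $a'/q'$ are distinct, so
$$
1\le|qa'-q'a|\le q\eta/2+q'\eta\le\tfrac12+q'\eta.
$$
Thus $q'\asymp1/\eta\asymp N/h$, and Theorem \ref{thm:FJK} applied to $a'/q'$ gives \eqref{eq:height}.

From \eqref{eq:height} we get $h\le C_0\mu^{-2}$, which yields the first two assertions. For the third, put $z_n:=e(an^2/q+\gamma n)$. Then $z_{n+q}=e(q\gamma)z_n$. By Theorem \ref{thm:FJK}, the sum of $z_n$ over $1\le n\le r$ is $O(\sqrt q)$ for $r\le q$. Summing a geometric series, we see that all partial sums of $z_n$ are $O(\sqrt q/\|q\gamma\|)$. The sequence $e((\xi-a/q)n^2)$ has variation $O(N^2\eta/q)$ on $[1,N]$. By partial summation,
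$$
\mu\sqrt N<|S|\ll\Big(1+\frac{N^2\eta}q\Big)\frac{\sqrt q}{\|q\gamma\|}=\frac{Nh}{\sqrt q\,\|q\gamma\|}.
$$
Hence $\|q\gamma\|\ll\mu^{-3}(N/q)^{1/2}$, as claimed.
\end{proof}

Let $\tau$ be the divisor function. We will show that, for $k,k'\sim K$,
\begin{equation}\label{eq:overlap}
\P(X_k>\mu,\ X_{k'}>\mu)\ll\mu^{-\sigma}\Big(\mu^{-4}+\frac{\tau(k)\tau(k')\gcd(k,k')}K\Big).
\end{equation}
Since $\tau(k)\ll K^{1/8}$ and $\sum_{k,k'\sim K}\gcd(k,k')\ll K^2\log2K$, averaging \eqref{eq:overlap} over $k$ and $k'$ gives the proposition.

The variable $y:=A\al$ is uniformly distributed modulo one. Suppose that $y$ is irrational and $X_k>\mu$. By Lemma \ref{lm:inverse} with $\xi=ky$, the point $y$ lies in an interval
$$
I_x:=\Big[x-\frac\rho{qk},\,x+\frac\rho{qk}\Big],\qquad x=\frac a{qk},\quad\gcd(a,q)=1,\quad q\le Q.
$$
In family (II) we also have $\|qk\beta\|\ll\mu^{-2}(Q/q)^{1/2}$. This confines $\beta$ to a set, independent of $\al$, of measure $O(w(q))$, where
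$$
w(q):=\mu^{4-\sigma}(Q/q)^{1/2}.
$$
In family (I) there is no further condition, and $w(q)\ge1$. Define $x'$, $q'$ and $I'_{x'}$ in the same way for $k'$. In both families,
\begin{equation}\label{eq:pairs}
\P(X_k>\mu,\ X_{k'}>\mu)\ll\sum_{(x,x')}|I_x\cap I'_{x'}|\;w(\max\{q,q'\}),
\end{equation}
where pairs $(x,x')$ are counted up to a common integer translation. Note that $\rho Q\ll\mu^{-4}$.

\medskip

\emph{Distinct centres.} Fix $q,q'$ and put $u:=qk$, $v:=q'k'$. If $x=a/u$ and $x'=a'/v$ are distinct and the intervals meet, then
$$
0<|av-a'u|\le\rho(u+v).
$$
The integer $av-a'u$ is a multiple of $\gcd(u,v)$, and each such value comes from $\gcd(u,v)$ pairs. So there are at most $2\rho(u+v)$ pairs. Each overlap has length at most $2\rho/\max\{u,v\}$, so their total length is at most $8\rho^2$. These terms contribute to \eqref{eq:pairs}
$$
\ll\rho^2\sum_{q,q'\le Q}w(q)\ll\mu^{4-\sigma}\rho^2Q^2\ll\mu^{-\sigma-4}.
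$$

\emph{Equal centres.} Let $x=x'$ have denominator $r$ in lowest terms. Put $d:=\gcd(r,k)$, $d':=\gcd(r,k')$ and $d_0:=\min\{d,d'\}$. Then $q=r/d$ and $q'=r/d'$, so
$$
\max\{q,q'\}=r/d_0\le Q.
$$
The overlap has length at most $2\rho d_0/(rK)$, and there are at most $r$ such $x$ modulo one. Moreover, $r$ is a multiple of the least common multiple $[d,d']$. These terms contribute
$$
\ll\frac{\mu^{4-\sigma}\rho}K\sum_{d\mid k}\sum_{d'\mid k'}d_0\sum_{\substack{r\le Qd_0\\ [d,d']\mid r}}\Big(\frac{Qd_0}r\Big)^{1/2}
\ll\frac{\mu^{4-\sigma}\rho Q}K\sum_{d\mid k}\sum_{d'\mid k'}\frac{d_0^2}{[d,d']}.
$$
Finally, $d_0^2/[d,d']\le\gcd(d,d')\le\gcd(k,k')$. This proves \eqref{eq:overlap}, and with it Proposition \ref{prop:low}.
\qed

\section{Proof of the lower bounds and of Theorem \ref{thm:main1}}

\subsection{Frequencies close to a rational}

Koksma's inequality gives
\begin{equation}\label{eq:koksma}
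|S_M(1)|\le2\pi MD_M,
\end{equation}
so it suffices to make one Weyl sum large. As in \cite{FJK,HLS}, we take $\al$ close to a rational number whose Gauss sum does not vanish.

\begin{lm}\label{lm:rational}
There are $c_1\in(0,\frac12)$ and an integer $L_0\ge700$ with the following property. Let $\gcd(2aA,q)=1$, let $L\ge L_0$ be an integer, and put $M:=Lq$. Suppose that $|\al-a/q|\le c_1M^{-2}$. In family (II), suppose also that $|\beta-b/q|\le c_1M^{-1}$ for some $b\in\Z$. Then $|S_M(1)|\ge\frac12L\sqrt q$.
\end{lm}

\begin{proof}
Let $y_n$ be the sequence $x_n$ with $\al,\beta$ replaced by $a/q,b/q$. Put $U_r:=\sum_{n\le r}e(y_n)$. The sequence $e(y_n)$ has period $q$, and the Gauss sum $U_q$ has modulus $\sqrt q$. Hence $|U_M|=L\sqrt q$.

By Theorem \ref{thm:FJK}, $U_r\ll\sqrt q$ for $r\le q$. Thus $|U_r|\le2L\sqrt q$ for all $r\le M$ if $L_0$ is large. The variation of $e(x_n-y_n)$ on $[1,M]$ is $O(c_1)$, which is at most $1/4$ if $c_1$ is small. Partial summation now gives $|S_M(1)|\ge L\sqrt q-\frac14\cdot2L\sqrt q$.
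\end{proof}

\begin{proof}[Proof of \eqref{eq:lower}]
Let $1\le t\le\sqrt{N/L_0}$ and put $X:=N/(L_0t^2)\ge1$. Take $q\le X$ with $\gcd(2aA,q)=1$, and set $L:=\lfloor N/q\rfloor\ge L_0$. Then $N/2\le M\le N$. Suppose that $|\al-a/q|\le c_1N^{-2}$ and, in family (II), that $|\beta-b/q|\le c_1N^{-1}$ for some $b$. Lemma \ref{lm:rational} gives
$$
|S_M(1)|\ge\frac M{2\sqrt q}\ge\frac N{4\sqrt X}>2\pi t\sqrt N,
$$
so $Z_N>t\sqrt N$ by \eqref{eq:koksma}.

These intervals for $\al$ are pairwise disjoint. The number of fractions $a/q$ modulo one is $\gg X^2$. In family (I), the total measure is therefore $\gg X^2N^{-2}\gg t^{-4}$. In family (II), the admissible $\beta$ have measure $2c_1q/N$, and the total is $\gg X^3N^{-3}\gg t^{-6}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main1}}

\emph{The convergent case.} By monotonicity, $\sum_jg(2^j)^{-\sigma}<\infty$, and hence $g(2^j)\ge j^{1/\sigma}$ for large $j$. Fix $\eps>0$. For large $j$ we may apply \eqref{eq:upper} with $N=2^{j+1}$ and $t=\eps g(2^j)$. By the Borel--Cantelli lemma, almost surely
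$$
Z_{2^{j+1}}\le\eps g(2^j)2^{(j+1)/2}
$$
for all large $j$. For $2^j\le M\le2^{j+1}$ this gives $MD_M\le\sqrt2\,\eps g(M)\sqrt M$. Letting $\eps\to0$ along a sequence, we find that the $\limsup$ vanishes.

\medskip

\emph{The divergent case.} In family (II), the claim follows from Theorem \ref{thm:FK} and \eqref{eq:koksma}. In family (I), fix an integer $H\ge L_0$ and put
$$
L(q):=\lceil Hg(q^2)^2\rceil,\qquad\psi(q):=\frac{c_1}{qL(q)^2}.
$$
Then $\psi$ is non-increasing, and $\sum\psi(q)=\infty$ by the substitution $N=q^2$ in the corresponding integral.

We use Khinchin's theorem with denominators in a progression, which is a special case of \cite[Theorem 4.2]{Har}. It says that, for almost every $\al$, the inequality $|q\al-a|<\psi(q)$ has infinitely many solutions with $q\equiv1\pmod{2|A|}$. Reducing $a/q$ to lowest terms preserves the inequality, because $\psi$ is monotone. It also keeps $q$ coprime to $2A$. For irrational $\al$, we thus obtain infinitely many solutions with $\gcd(2aA,q)=1$.

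For almost every $\al$, only finitely many $q$ satisfy $\|q\al\|<q^{-3}$. Hence all but finitely many of our solutions have $L(q)\le q$. For these, $M:=qL(q)\le q^2$ and $|\al-a/q|\le c_1M^{-2}$. Lemma \ref{lm:rational} yields
$$
|S_M(1)|\ge\tfrac12\sqrt{L(q)M}\ge\tfrac12\sqrt H\,g(M)\sqrt M.
$$
Since $H$ is arbitrary, \eqref{eq:koksma} shows that the $\limsup$ is infinite.
\qed

\section{Proof of the bounds for higher powers (Theorem \ref{thm:main3})}

For a fixed quadruple, consider the non-singular surface
$$
k_1n_1^\nu+k_2n_2^\nu=k_3n_3^\nu+k_4n_4^\nu.
$$
The exponent in Theorem \ref{thm:HB} is at most $52/27+\eps$. Summing over the greatest common divisor of the $n_i$, we find that $O(N^{39/20})$ solutions in $[1,N]^4$ lie on no line.

It is classical that, for $\nu\geq3$, a diagonal surface contains only the $3\nu^2$ lines obtained by splitting its four terms into two vanishing pairs. A solution in positive integers on such a line satisfies
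\begin{equation}\label{eq:lines}
k_1n_1^\nu=k_in_i^\nu\qquad\text{for }i=3\text{ or }i=4.
\end{equation}
If \eqref{eq:lines} holds, then every prime dividing $k_1$ exactly once also divides $k_i$. Hence $k_1\mid\bad$ and $\bad\ge K$. A generic quadruple therefore has no solutions on lines, and it contributes $O(N^{39/20})$ solutions in all.

For an interval $I$, let $\mathcal R(I)$ be the number of solutions of $n_1^\nu+n_2^\nu=n_3^\nu+n_4^\nu$ in $I^4$. Those on lines have $\{n_1,n_2\}=\{n_3,n_4\}$. Consequently,
\begin{equation}\label{eq:energy}
\sum_{I\in\cD_j}\mathcal R(I)\ll2^jN+N^{39/20},\qquad\mathcal R([1,N])\ll N^2.
\end{equation}
By \eqref{eq:holder}, a non-generic quadruple contributes at most $\mathcal R(I)$ to $\cN(K,I)$. Lemma \ref{lm:generic} now gives
$$
K^{-3}\sum_{I\in\cD_j}\cN(K,I)\ll K^{-\delta}2^jN+N^{39/20}.
$$
By Lemma \ref{lm:fourth},
$$
\|Y_K\|_4\ll K^{-\delta/4}\sqrt N+N^{39/80}\log N.
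$$
Summing over the $O(\log N)$ values of $K$ in \eqref{eq:blocks}, we obtain $\|Z_N\|_4\ll\sqrt N$.

It follows that $\P(Z_N>t\sqrt N)\ll t^{-4}$ for all $t>0$. The almost sure bound is then proved exactly as the convergent case of Theorem \ref{thm:main1}.

For the lower bound, we have $\E|S_N(1)|^2=N$, and $\E|S_N(1)|^4\ll N^2$ by \eqref{eq:energy}. H\"older's inequality gives
$$
\E|S_N(1)|\ge\frac{(\E|S_N(1)|^2)^{3/2}}{(\E|S_N(1)|^4)^{1/2}}\gg\sqrt N.
$$
By \eqref{eq:koksma}, $\E[ND_N]\gg\sqrt N$, and Theorem \ref{thm:main3} is proved.
\qed

\end{document}
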